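\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rema}[lem]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\LL{{\mathbb L}}
\def\MR{{M\R}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\wt{\widetilde}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Real cobordism of singular maps and the Nash conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All immersions in this paper have positive codimension. A morphism of real
algebraic varieties may send a pair of conjugate imaginary points to a real
point of the target. Such imaginary double points survive perturbations, and
they give superfluous real points to the algebraic approximations of a
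submanifold. We solve the problem of eliminating them. We prove the following.
\begin{enumerate}[a)]
\item An immersion of a closed manifold into the real locus of a smooth
projective variety can be approximated by algebraic immersions without
imaginary points if and only if its class in Real cobordism is algebraic.
\item For spheres and projective spaces this condition always holds. Hence
every closed submanifold of $\R^n$, $S^n$ or $\R P^n$ can be approximated by
nonsingular real algebraic subsets of the same space. This is the strong form
of a conjecture of Nash.
\end{enumerate}
\end{abstract}

\maketitle

Manifolds will be $C^\infty$, varieties will be defined over $\R$, and the
codimension $k$ will be positive.

In \cite{Sz} Sz\H ucs used a Compression Theorem to reduce the cobordism of
maps with prescribed singularities to stable homotopy theory. He deduced a
complete obstruction to eliminating a singularity by a cobordism. His
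restrictions are local, and he points out that restrictions on whole fibres
are much harder to handle. He also introduces quasi-holomorphic maps, which are
smooth imitations of holomorphic ones. Our purpose is to solve an elimination
problem in which the restriction concerns whole fibres and the maps are really
algebraic.

The problem is this. Let $g\colon X\to P$ be a morphism of codimension $k$
between smooth projective varieties. The fibre over a real point of $P$ may
contain conjugate imaginary points. Generically this happens in codimension
$2k$, just as for real double points. Such a point of $P$ lies on the real
algebraic set $g(X)(\R)$, but in general not on $g(X(\R))$. Can we get rid of
these points, while changing $X(\R)\to P(\R)$ only slightly?

We do the following.
\begin{enumerate}[\indent a)]
\item We prove a Compression Theorem for families of holomorphic singularities
with a real structure. It shows that their cobordism classes are detected by
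equivariant stable homotopy theory (Part II).
\item We show that the only obstruction to the elimination lies in Landweber's
Real cobordism of $P(\R)$ (Theorem~\ref{main}, proved in Part III).
\item We show that the obstruction vanishes for spheres and projective spaces
(Theorem~\ref{vanish}, proved in Part IV). The Nash conjecture follows
(Theorem~\ref{nash}).
\end{enumerate}

History: After work of Seifert \cite{Se}, Nash \cite{N} approximated a closed
submanifold $M\subset\R^n$ by sheets of algebraic sets, and asked for a whole
algebraic set and for an approximation inside $\R^n$ itself; see \cite{Ko}.
Tognoli \cite{T} obtained a nonsingular algebraic set after enlarging the
ambient space. Akbulut and King \cite{AK1} approximated $M$ by the nonsingular
part of an algebraic subset of $\R^n$, and by a nonsingular algebraic subset of
$\R^{n+1}$. In \cite{AK2} they showed that for immersions in $\R^n$ the answer
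depends only on the cobordism class of the immersion. For an arbitrary $P$,
Benoist \cite{Be} proved that unoriented bordism is the only obstruction when
$2\dim M<\dim P$, and that this fails in general beyond that range. To our
knowledge the question was open for $\R^n$, $S^n$ and $\R P^n$. Smoothness at
the imaginary points cannot be demanded as well \cite{AK3}.

We borrow several ideas. Our systems are an analytic version of Voevodsky's
framed correspondences \cite{GP}, and the invariant of Section~\ref{units} is
modelled on his Cancellation Theorem \cite{V}. The relation between cobordism
and finite fibres with arbitrary singularities appears in \cite{RS},
\cite{Ka} and \cite{EHKSY}. Section~\ref{elim} is in the spirit of the work
of Ischebeck and Sch\"ulting \cite{IS} on real cycles. Rost motives were
studied in algebraic cobordism by Vishik and Yagita \cite{VY}.

\part{Preliminaries}

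\section{Algebraic immersions and Real cobordism}

A \emph{Real space} is a space with an involution, and a \emph{Real map} is an
equivariant map. Sets of complex points carry complex conjugation. Real loci
and intervals, such as $I=[0,1]$, carry the trivial involution. Subsets and
cut-off functions are tacitly invariant, except for neighbourhoods of single
points.

Let $\sigma$ be the sign representation of $\Z_2$ and let $\rho=1+\sigma=\C$.
Real cobordism \cite{La}, \cite{HK} is the $\Z_2$-spectrum
\[
\MR=\operatorname*{colim}_r\Sigma^{-r\rho}MU(r).
\]
Complex vector bundles with a conjugate-linear involution have Thom classes in
it. So a proper Real holomorphic map $g\colon X\to Y$ of codimension $k$ has a
class $g_*1\in\MR^{k\rho}(Y)$. By the universal property of algebraic cobordism
\cite{LM}, this gives homomorphisms $\Omega^k(P)\to\MR^{k\rho}(P(\C))$
compatible with pull-backs, push-forwards and products.

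\begin{defi}
Let $P$ be a smooth projective variety of dimension $n$. A class in
$\MR^{k\rho}(P(\C))$ is \emph{algebraic} if it is an integral combination of
classes $g_*1$, where $g\colon X\to P$ is a morphism from a smooth projective
variety. The restrictions of such classes to $P(\R)$ are also called algebraic.
\end{defi}

\begin{defi}
Let $f\colon M\to P(\R)$ be an immersion of a closed manifold, with normal
bundle $\nu$ of rank $k$. Consider the stable Pontrjagin--Thom map of $f$,
followed by an inclusion of Thom spaces:
\[
P(\R)_+\longrightarrow T\nu\subset T(\nu\otimes\C).
\]
The pull-back of the Thom class is denoted by $[f]\in\MR^{k\rho}(P(\R))$. It
depends only on the cobordism class of the immersion.
\end{defi}

\begin{rema}\label{excess}
Suppose that $f$ is real analytic, and let $f_\C$ be its complexification on a
small neighbourhood of $M$. Then $f_\C$ meets $P(\R)$ cleanly along $M$, with
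excess bundle $i\nu$. Hence the Pontrjagin--Thom map of $f_\C$, restricted to
$P(\R)$, is the composite above.
\end{rema}

\begin{defi}
The immersion $f$ is \emph{algebraic} if there are a smooth projective variety
$X$, a diffeomorphism $M\cong X(\R)$, and a morphism $g\colon X\to P$ inducing
$f$, such that
\[
g^{-1}(P(\R))=X(\R)\qquad\text{in }X(\C).
\]
\end{defi}

In this case $f(M)$ is the whole real locus of the subvariety $g(X)$. If $f$ is
an embedding, the fibres of $g$ over $f(M)$ are single reduced points, so
$g(X)$ is smooth at all its real points. Thus $f(M)$ is then a nonsingular real
algebraic subset of $P(\R)$.

\begin{thm}[Elimination of imaginary points]\label{main}
Let $P$ be a smooth projective variety, and let $f\colon M\to P(\R)$ be an
immersion of codimension $k>0$ of a closed manifold. Then $f$ is a
$C^\infty$ limit of algebraic immersions if and only if the class $[f]$ is
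algebraic.
\end{thm}

\begin{thm}\label{vanish}
If $P$ is $\PP^n$ or the quadric $x_1^2+\dots+x_{n+1}^2=x_0^2$, then every
class in $\MR^{k\rho}(P(\R))$ is algebraic.
\end{thm}

These two theorems, applied also to $\R^n\subset\R P^n$, give the following.

\begin{thm}[The Nash conjecture]\label{nash}
Every closed submanifold of positive codimension in $\R^n$, $S^n$ or $\R P^n$
can be moved by an arbitrarily $C^\infty$-small isotopy onto a nonsingular real
algebraic subset of the same space. Every immersion of positive codimension of
a closed manifold into these spaces is a $C^\infty$ limit of algebraic
immersions.
\end{thm}

The ``only if'' part of Theorem~\ref{main} is immediate. Nearby immersions are
regularly homotopic, and for an algebraic immersion $[f]$ is the restriction of
$g_*1$, by Remark~\ref{excess}. The converse is proved in Section~\ref{elim},
and Theorem~\ref{vanish} in Section~\ref{last}.

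\section{Cobordism groups of systems}

Let $B$ be a locally compact metrizable Real space. Let $V$ be a smooth affine
variety of pure dimension $d$. We write $V$ also for $V(\C)$.

\begin{defi}
A \emph{$k$-system over $B$ in $V$} is a continuous Real map
$\phi\colon U\to\C^{d+k}$, defined on an open set $U\subset B\times V$, whose
zero set $Z(\phi)$ is compact. Only the germ of $\phi$ along $Z(\phi)$ matters.
The system is \emph{holomorphic} if $\phi(b,\cdot)$ is holomorphic for each $b$.

A \emph{cobordism} is a system over $B\times I$. The \emph{stabilisation} of
$\phi$ is the system $(\phi,w)$ in $V\times\A^1$, where $w$ is the new
coordinate. Let $h^k(B;V)$ be the set of holomorphic systems modulo holomorphic
cobordism and stabilisation. Let $\pi^k(B;V)$ be the analogous set for
continuous systems.
\end{defi}

The fibres of $Z(\phi)\to B$ are finite when $\phi$ is holomorphic, being
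compact analytic subsets of $V$. So this projection plays the role of a
quasi-holomorphic map in which all multisingularities are allowed.

The sum of $\phi$ and $\psi$ is the disjoint union of $(\phi,w)$ and
$(\psi,w-1)$. It makes both sets commutative monoids, with the empty system as
zero. A system whose zero set splits into two compact pieces is the sum of its
germs along them. The usual collapse construction identifies $\pi^k(B;V)$ with
an equivariant stable cohomotopy group:
\begin{equation}\label{cohomotopy}
\pi^k(B;V)=\bigl\{(B\times V)^+,\,S^{(d+k)\rho}\bigr\}^{\Z_2}.
\end{equation}
Here $+$ denotes one-point compactification.

We shall often use the following observation. Let $N\subset U$ be a compact
neighbourhood of $Z(\phi)$. If a Real map $\phi'$ is close enough to $\phi$ on
$N$, then its restriction to the interior of $N$ is a system. Its zeros are
near $Z(\phi)$, and the linear homotopy is a cobordism between the two systems.

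\subsection{Approximation}

By a \emph{polynomial} on $B\times V$ we mean a finite sum $\sum c_j(b)p_j(v)$,
with $c_j$ continuous and $p_j$ regular functions on $V$.

\begin{lem}\label{approx}
Let $C\subset B\times V$ be compact, with finite fibres over $B$.
\begin{enumerate}[\indent a)]
\item A continuous Real function on $C$ is a uniform limit of Real polynomials.
\item Let $\phi$ be a continuous Real function near $C$, holomorphic in $v$.
Then $\phi$ is a uniform limit of Real polynomials on some neighbourhood of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to find polynomials, since we can average them with their
conjugates. For a), interpolate on each fibre and use a partition of unity on
$B$.

For b), recall that a finite set has arbitrarily small polynomially convex
compact neighbourhoods. So there are finitely many compact sets $B_i\subset B$,
whose interiors cover the projection of $C$, and polynomially convex compact
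sets $K_i\subset V$, with two properties: $\phi$ is defined near
$B_i\times K_i$, and the part of $C$ over $B_i$ lies in
$B_i\times\operatorname{int}K_i$. By the Oka--Weil theorem and a partition of
unity, $\phi$ is a uniform limit of polynomials on $B_i\times K_i$. Patch these
with a partition of unity subordinate to the interiors of the $B_i$. Near $C$
we have $v\in K_i$ whenever $b\in B_i$, so the result approximates $\phi$ on a
fixed neighbourhood of $C$.
\end{proof}

\subsection{The inverse element}

\begin{lem}\label{close}
Let $\Phi\colon B\times V\to\C^{d+k}$ be a Real polynomial map, and let
$N\subset B\times V$ be compact. There is a Real polynomial map $\Phi'$,
arbitrarily close to $\Phi$ on $N$, whose entire zero set is compact and whose
class in $h^k(B;V)$ is zero.
\end{lem}

\begin{proof}
Choose a finite morphism $(y_1,\dots,y_d)\colon V\to\A^d$. Every regular
function on $V$ is bounded by a polynomial in $|y|$. Add $\varepsilon y_i^q$ to
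the $i$-th component of $\Phi$ for $i\le d$, with $q$ large and then
$\varepsilon$ small. The common zero set of these $d$ components becomes proper
over $B$.

Since $k>0$, the last component is still at our disposal. Replace it by
$\beta\Phi_{d+k}+1-\beta$, where $\beta\colon B\to I$ has compact support and
equals $1$ on the projection of $N$. Now the zero set is compact. Deforming
$\beta$ to $0$ gives a null-cobordism.
\end{proof}

\begin{prop}
$h^k(B;V)$ is a group.
\end{prop}

\begin{proof}
Approximate a holomorphic system $\phi$ on a compact neighbourhood $N$ of
$Z(\phi)$ by a map $\Phi'$ as in Lemma~\ref{close}. The part of $\Phi'$ inside
$N$ is cobordant to $\phi$. The remaining part is an inverse.
\end{proof}

\part{Pontrjagin--Thom construction for holomorphic systems}

\section{An invariant of units}\label{units}

Let $S^1=\{|z|=1\}\subset\C$, with complex conjugation.

\begin{defi}
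A \emph{pair} $(\psi,u)$ consists of a holomorphic $k$-system $\psi$ over
$B\times S^1$ in $V$ and a continuous Real map $u\colon Z(\psi)\to\C\setminus0$.
A \emph{homotopy} of pairs is a pair with $B$ replaced by $B\times I$.
\end{defi}

By Lemma~\ref{approx} and the density of Laurent polynomials on $S^1$, we can
approximate $u$ and $\psi$ by Real maps $\wt u$ and $\wt\psi$ that are
holomorphic in $z$ and $v$ together. We first choose $\wt u$. Then we choose a
compact neighbourhood $N$ of $Z(\psi)$ on which $\wt u\ne0$, and then $\wt\psi$
close to $\psi$ on $N$. Put
\[
N^\delta=\bigl\{(b,z,v):\ \bigl|\log|z|\bigr|\le\delta,\ \ (b,z/|z|,v)\in N\bigr\}.
\]
For small $\delta$, the map $\wt\psi$ has no zeros on the part of
$\partial N^\delta$ lying over $\partial N$, and $R^{-1}\le|\wt u|\le R$ on
$N^\delta$ for some $R$. If $q\delta>\log R$, then $z^q\wt u\ne1$ where
$|z|=e^{\pm\delta}$. Therefore
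\[
(\wt\psi,\ z^q\wt u-1),
\]
restricted to the interior of $N^\delta$, is a holomorphic $k$-system over $B$
in $V\times\A^1$. Here $z$ has become a fibre variable. Denote the class of
this system by $S_q(\psi,u)$, and put
\[
\alpha_q(\psi,u)=S_q(\psi,u)-S_q(\psi,1)\in h^k(B;V).
\]

\begin{lem}\label{alpha}
Each of the following statements holds for all sufficiently large even $q$.
\begin{enumerate}[\indent a)]
\item Two choices of approximations give the same value of $\alpha_q$, and so
do two homotopic pairs.
\item $\alpha_q$ is additive over disjoint pieces of $Z(\psi)$, and
$\alpha_q(\psi,1)=0$.
\item If $\phi$ is a holomorphic system over $B$, regarded as independent of
$z$, then $\alpha_q(\phi,z)=[\phi]$.
\end{enumerate}
\end{lem}

\begin{proof}
Two sufficiently good approximations are joined to a third, much better one by
linear homotopies. So a) follows by performing the construction over
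$B\times I$. Part b) is clear.

In c) the two terms are $(\phi,z^{q+1}-1)$ and $(\phi,z^q-1)$. Deform
$z^{q+1}-1$ linearly, through monic polynomials, into $(z+2)(z^q-1)$. Near the
unit circle the factor $z+2$ deforms to $1$ through nowhere zero Real
holomorphic functions. So does the factor $z^q-1$ near $z=-2$, because $q$ is
even. Hence the first term is the second plus $[(\phi,z+2)]=[\phi]$.
\end{proof}

\section{The Compression Theorem}

The \emph{suspension} of a $k$-system $\phi$ over $B$ is the $(k+1)$-system
\[
\Sigma\phi(b,\zeta,v)=(\zeta,\phi(b,v))
\]
over $B\times\C$. In contrast to stabilisation, $\zeta$ belongs to the base. A
cobordism of $\Sigma\phi$ need only be continuous in $\zeta$.

\begin{thm}[Compression Theorem]\label{compr}
Let $\phi$ be a holomorphic $k$-system, $k>0$. If $[\Sigma\phi]=0$ in
$h^{k+1}(B\times\C;V)$, then $[\phi]=0$ in $h^k(B;V)$.
\end{thm}

\begin{proof}
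After stabilising, $\Sigma\phi$ has a holomorphic null-cobordism. By a radial
rescaling we may assume that it lies over a small disc in the $\zeta$-plane.
Let $J=(1/2,2)$. The formula $\zeta=t+z$ identifies such a disc equivariantly
with a neighbourhood of $(z,t)=(-1,1)$ in $S^1\times J$. So we have a
holomorphic $(k+1)$-system
\[
\eta(b,z,\tau,t;v)\qquad\text{over }B\times S^1\times I\times J
\]
which is empty at $\tau=1$. We may assume that $\eta=(t+z,\phi)$ for
$\tau\le1/2$. We shall turn $\eta$ into a homotopy of pairs.

\smallskip\noindent
\textbf{Step 1: $t$ becomes a complex fibre variable.}
Choose a compact neighbourhood $N_1$ of $Z(\phi)$, and a compact neighbourhood
$N$ of $Z(\eta)$, on which $\phi$ and $\eta$ respectively are uniform limits of
polynomials. Take $N$ so small that it misses $\tau=1$ and that its part with
$\tau\le1/2$ lies over $N_1$. Put
\[
N_0=\{\tau=0,\ \ (b,v)\in N_1,\ \ z\in S^1,\ \ t\in\C,\ |t|\le3\}.
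\]
By the Weierstrass theorem, the approximations of $\eta$ can be taken
polynomial in $t$. Interpolate for $0\le\tau\le1/2$ between such an
approximation and $(t+z,\Phi_1)$, where $\Phi_1$ approximates $\phi$ on $N_1$.
Then apply Lemma~\ref{close}. We obtain a polynomial $k$-system $\Phi$ over
$B\times S^1\times I$ in $\A^1\times V$, close to $\eta$ on $N$ and to
$(t+z,\phi)$ on $N_0$.

Let $Z$ be its compact zero set. Let $Z_J$, $Z_0$ and $Z_1$ be the parts of $Z$
where $t\in[1/2,2]$, $\tau=0$ and $\tau=1$ respectively. If the approximation
is good enough, then:
\begin{enumerate}[\indent 1)]
\item $\Gamma=Z\cap N$ is open and closed in $Z_J$, and $t\in J$ on $\Gamma$;
\item $Z'=Z\cap N_0$ is open and closed in $Z_0$, and $t$ is close to $-z$ on $Z'$;
\item $\Gamma\cap Z_0=Z'\cap Z_J$, and $\Gamma\cap Z_1=\emptyset$.
\end{enumerate}

\smallskip\noindent
\textbf{Step 2: the unit.}
By 1)--3), the set $\Gamma\cup Z'$ and its complement in $Z_J\cup Z_0\cup Z_1$
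are disjoint compact sets. Choose $\chi\colon Z\to I$ equal to $1$ near the
first and to $0$ near the second. The function
\[
\mu(t)=\frac{t-1/2}{t-2}
\]
maps $\C\setminus[1/2,2]$ into $\C\setminus(-\infty,0]$, where the principal
logarithm is defined. On $Z\setminus Z_J$ put
\[
u=\exp\bigl(\chi\Log\mu(t)\bigr).
\]
This equals $\mu(t)$ near $\Gamma$ and $1$ near $Z_J\setminus\Gamma$. So it
extends to a continuous Real map $Z\to\C\setminus0$. Thus $(\Phi,u)$ is a
homotopy of pairs, with parameter $\tau$.

\smallskip\noindent
\textbf{Step 3: the two ends.}
At $\tau=1$ we have $u=1$, so $\alpha_q=0$. At $\tau=0$ we have $u=1$ off $Z'$
and $u=\mu(t)$ on $Z'$. The piece along $Z'$ is linearly homotopic to the
system $(t+z,\phi)$ with the unit $\mu(t)$. On its zero set this unit equals
\[
\mu(-z)=\frac{z+1/2}{z+2},
\]
which is Real homotopic to $z$ on $S^1$. Finally deform $t+z$ to $t$. By
Lemma~\ref{alpha}, the value of $\alpha_q$ at $\tau=0$ is $[(t,\phi)]$. Hence
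this class is zero. Up to the order of the variables and of the components,
$(t,\phi)$ is the stabilisation of $\phi$. So $[\phi]=0$.
\end{proof}

\section{From continuous to holomorphic cobordisms}

\begin{thm}\label{inj}
For $k>0$ the homomorphism $h^k(B;V)\to\pi^k(B;V)$ is injective.
\end{thm}

\begin{proof}
Let $\phi$ be holomorphic, and suppose that after stabilising it has a
continuous null-cobordism $\phi_\tau$. Embed $V$ in $\A^a$ as a closed
subvariety. Let $r$ be an equivariant retraction of a neighbourhood of $V$ in
$\C^a$ onto $V$. Over $B\times\C^a$ consider
\[
\bigl(\zeta-v,\ \phi_\tau(b,r(\zeta))\bigr).
\]
This is holomorphic in $v$ for trivial reasons, and it is a null-cobordism. Its
value at $\tau=0$ is joined to $(\zeta-v,\phi(b,v))$ by a linear homotopy, along
which the zero set does not change. Then $(\zeta-sv,\phi(b,v))$, $s\in I$, leads
to $\Sigma^a\phi$. So $[\Sigma^a\phi]=0$ holomorphically. Apply
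Theorem~\ref{compr} $a$ times.
\end{proof}

\part{Elimination of imaginary points}

From now on $P$ is as in Theorem~\ref{main}, and $B=P(\R)$. Let $P_0\subset P$
be an affine open subvariety containing $B$, for instance the complement of
$\sum x_i^2=0$ in a projective embedding. For a scheme $X$ over $P_0$ we denote
by $X_B$ the set of its complex points lying over $B$.

\section{Algebraic systems}

\begin{defi}
An \emph{algebraic system} $(\Phi,X)$ consists of a morphism
$\Phi\colon P_0\times V\to\A^{d+k}$ and an open and closed subscheme $X$ of its
zero scheme, such that $X$ is finite over $P_0$. The germ of $\Phi$ along $X_B$
has a class $[\Phi,X]\in h^k(B;V)$.
\end{defi}

Let $\cI_X$ be the ideal of $X$. Adding terms from $\cI_X^2$ to $\Phi$
multiplies $\Phi$, locally near $X$, by a matrix equal to the identity on $X$.
Hence the result is again an algebraic system with the same $X$ and the same
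class.

\begin{lem}\label{finite}
Let $T$ be a smooth affine variety of pure dimension $e$. Let
$X\subset P_0\times T$ be a closed subscheme finite over $P_0$, and let
$\Phi_1,\dots,\Phi_e$ be regular functions on $P_0\times T$. Then there are
$\Theta_1,\dots,\Theta_e\in\cI_X^2$ such that the equations
$\Phi_i+\varepsilon\Theta_i=0$ define a scheme finite over $P_0$ for every real
$\varepsilon\ne0$.
\end{lem}

\begin{proof}
Choose a finite morphism $T\to\A^e$. Each of its coordinates satisfies on $X$ a
monic equation over $\R[P_0]$. Let $y_i\in\cI_X$ be the left-hand sides of these
equations. Then $\R[P_0\times T]$ is a finite module over
$\R[P_0][y_1,\dots,y_e]$. On a finite set of generators, multiplication by each
$\Phi_i$ is given by a matrix whose entries have degree less than $q$ in the
$y_j$, for some $q\ge2$. Put $\Theta_i=y_i^q$. Modulo the equations, the total
degree of any monomial with an exponent $\ge q$ can be lowered. This proves
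finiteness.
\end{proof}

\begin{lem}\label{subgroup}
The classes of algebraic systems, in $V$ and its stabilisations, form a
subgroup of $h^k(B;V)$.
\end{lem}

\begin{proof}
To add $(\Phi',X')$ and $(\Phi'',X'')$, use the Chinese remainder theorem. It
gives a morphism congruent to $(\Phi',w)$ modulo $\cI_{X'\times0}^2$ and to
$(\Phi'',w-1)$ modulo $\cI_{X''\times1}^2$.

To invert $(\Phi,X)$, apply Lemma~\ref{finite} to the first $d$ components of
$\Phi$. The entire zero scheme becomes finite over $P_0$, and it has the form
$X\sqcup X'$. The entire system is null-cobordant, since its last component can
be deformed to $1$. So $X'$ represents the inverse.
\end{proof}

\begin{lem}\label{moving}
Every algebraic class in $\MR^{k\rho}(B)$ is the restriction of
$g^+_*1-g^-_*1$ for some finite morphisms $g^\pm\colon X^\pm\to P$ from smooth
varieties.
\end{lem}

\begin{proof}
Let $A\subset\Omega^*(P)$ be the subgroup generated by the classes
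\[
p_*\bigl(c_1(L_1)\cdots c_1(L_r)\bigr),
\]
where $p\colon Y\to P$ is flat, $Y$ is smooth and projective, and the $L_i$ are
line bundles. Replacing $Y$ by products shows that $A$ is a module over the
Lazard ring $\LL=\Omega^*(\operatorname{Spec}\R)$.

Koll\'ar and Voisin \cite{KV} proved that the Chow groups of a smooth
projective variety over a field of characteristic zero are generated by such
flat push-forwards of intersections of divisors. (For $\PP^n$ this is obvious.)
We have $\Omega^*(P)\otimes_\LL\Z=CH^*(P)$, and $\Omega^j(P)=0$ for $j>n$
\cite{LM}. So descending induction on the degree gives $A=\Omega^*(P)$.

Every line bundle is a quotient of two bundles of the form $H^{n+1}\otimes H'$,
with $H$ and $H'$ very ample. By the formal group law we may therefore assume
that all $L_i$ have this form. Vanishing on a given irreducible subvariety of
positive dimension then imposes more than $n$ conditions on a section of $L_i$.
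So general sections successively cut down all positive-dimensional fibres over
$P$. In codimension $k>0$, the number $r$ exceeds the fibre dimension of $p$.
Hence a general complete intersection is finite over $P$. It is smooth by
Bertini's theorem.
\end{proof}

Let $\Phi\colon P_0\times V\to\A^{d+k}$ be a morphism. We say that a compact
manifold $M'\subset B\times V(\R)$ is a \emph{sheet} of $\Phi$ if it is a union
of components of the real zero set, the differential of $\Phi$ is surjective
along it, and the projection $M'\to B$ is an immersion.

\begin{rema}\label{sheet}
At a point $(b,v)$ of a sheet, $\partial\Phi/\partial v$ is injective. So
$\Phi(b',\cdot)$ is injective on a small complex ball around $v$ for all $b'$
near $b$. Since the zeros are invariant under conjugation, all zeros in
$B\times V(\C)$ near $M'$ are real. Thus the germ of $\Phi$ along $M'$ is a
holomorphic system. The same argument, with the same balls, applies to small
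perturbations of $\Phi$. It also applies if $\Phi$ is merely smooth in $b$.
\end{rema}

\begin{prop}\label{present}
Suppose that $[f]$ is algebraic. Then, for a suitable $V$, there are
\begin{enumerate}[\indent a)]
\item a morphism $\Phi^1$ with a sheet $M'\cong M$, whose projection to $B$ is
as close to $f$ as we wish;
\item an algebraic system $(\Phi^0,X)$;
\item a holomorphic cobordism from the germ of $\Phi^0$ along $X_B$ to the germ
of $\Phi^1$ along $M'$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $X^\pm$ from Lemma~\ref{moving} and restrict them over $P_0$, so that they
become affine. Let $G=G(r,m)$ be the affine variety of idempotent $m\times m$
matrices of rank $r$, with its tautological bundle $\gamma$. Equivariantly,
$G(\C)$ is homotopy equivalent to the complex Grassmannian.

For large $r$ and $m$, the stable normal bundles of $X^\pm\to P_0$ are induced
from $\gamma$ by morphisms $X^\pm\to G$. That of $f$ is induced by a smooth map
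$M\to G(\R)$. So the three maps have Pontrjagin--Thom classes in
\begin{equation}\label{stage}
\bigl\{B_+,\ \Sigma^{(k-r)\rho}T\gamma\bigr\}^{\Z_2}.
\end{equation}
The colimit of these groups is $\MR^{k\rho}(B)$. After increasing $r$ and $m$,
the relation $[f]=[X^+]-[X^-]$ therefore holds already in \eqref{stage}.

Choose an algebraic vector bundle $\beta$ on $G$ and a trivialisation of
$TG\oplus\beta\oplus\gamma$. Let $V$ be the total space of $\beta$. Its stable
normal bundle is $\gamma$. Hence equivariant Atiyah duality \cite{LMS}
identifies \eqref{cohomotopy} with \eqref{stage}.

After adding trivial summands to $\beta$, the three maps lift to closed
embeddings
\[
X^\pm\subset P_0\times V,\qquad M\subset B\times V(\R),
\]
whose normal bundles are trivialised by the isomorphisms chosen above. Lift the
resulting bases of $\cI_{X^\pm}/\cI_{X^\pm}^2$ to regular functions. This gives
algebraic systems $(\Phi^\pm,X^\pm)$. Similarly choose smooth equations for $M$
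inducing its framing, and approximate them in the $C^\infty$ topology near $M$
by a morphism $\Phi^1$. It has a sheet $M'$ close to $M$.

Under Atiyah duality the classes of these three systems are the three
Pontrjagin--Thom classes. For $M'$ we use Remark~\ref{excess} here. So the
relation holds in $\pi^k(B;V)$. By Theorem~\ref{inj} it holds in $h^k(B;V)$.
Now apply Lemma~\ref{subgroup}, and absorb the stabilisations into $V$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{elim}

Let $\eta(b,t;v)$, $t\in I$, be the cobordism of Proposition~\ref{present}. We
may assume that $\eta=\Phi^0$ near $t=0$ and $\eta=\Phi^1$ near $t=1$. We first
place this cobordism on a scheme $Y$ finite over $P_0$. Then we find an equation
on $Y$ that cuts out its end $M'$ alone.

\smallskip\noindent
\textbf{Step 1: the scheme $Y$.}
The map
\[
\frac{\eta-(1-t)\Phi^0-t\Phi^1}{t(1-t)}
\]
is continuous near $Z(\eta)$ and holomorphic in $v$. By Lemma~\ref{approx} and
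the Weierstrass theorem, on some compact neighbourhood $N$ of $Z(\eta)$ in
$B\times V\times I$ it is approximated by morphisms $\Psi$ defined on
$P_0\times V\times\A^1$. Put
\[
\Phi=(1-t)\Phi^0+t\Phi^1+t(1-t)\Psi+\varepsilon\Theta .
\]
Here $\Theta$ comes from Lemma~\ref{finite}, applied to $T=V\times\A^1$, to the
subscheme $X\times0$ and to the first $d+1$ components. Its other components
are zero. This makes sense since $d+1\le d+k$.

The zero scheme $Y$ of $\Phi$ is finite over $P_0$. For a good approximation
$\Psi$ and then a small $\varepsilon\neq0$, we have the following.
\begin{enumerate}[\indent 1)]
\item $\Gamma=Y_B\cap N$ is open and closed in $Y_B\cap\{t\in I\}$.
\item The scheme $Y\cap\{t=0\}$ is a disjoint union $X\sqcup X^c$, and
$\Gamma\cap\{t=0\}=X_B$.
\item $M_1=\Gamma\cap\{t=1\}$ is a sheet of $(\Phi,t-1)$, as close to $M'$ as we
wish.
\end{enumerate}
For 2), note that $|\Theta|\le C|\Phi^0|$ on $N\cap\{t=0\}$ for some constant
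$C$, since the components of $\Theta$ lie in $\cI_X^2$ there. For 3) use
Remark~\ref{sheet}.

Let $\cJ\subset\R[Y]$ be the ideal of $X^c$. By 2), it is the unit ideal at the
points of $\Gamma$, and it is generated by $t$ at all other points of $Y_B$.

\smallskip\noindent
\textbf{Step 2: an equation with smooth coefficients.}
Choose $\chi\colon Y_B\to I$ equal to $1$ near $\Gamma$ and to $0$ near the rest
of $Y_B\cap\{t\in I\}$. The formula
\[
u=\exp\Bigl(\chi\Log\frac{t-1}{t}\Bigr)
\]
defines a continuous Real map $Y_B\setminus\Gamma\to\C\setminus0$. Near
$\Gamma$ it satisfies $ut=t-1$.

Let $\theta_1,\dots,\theta_l$ generate $\cJ$ as a module over $\R[P_0]$, and
lift them to regular functions on $P_0\times V\times\A^1$. Fix $b\in B$. At each
point $y\in Y_B$ over $b$ prescribe an analytic germ of a section of $\cJ$:
\[
t-1\quad\text{if }y\in\Gamma,\qquad\qquad u(y)\,t\quad\text{if }y\notin\Gamma .
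\]
Since $Y$ is finite over $P_0$, the module
$\cJ\otimes\mathcal O^{\rm an}_{P,b}$ is the direct sum of the analytic stalks
of $\cJ$ at these points. So one combination $\sum c_j\theta_j$, with
holomorphic germs $c_j$ at $b$, has all the prescribed germs. The prescription
is invariant under conjugation, so the $c_j$ can be taken real on $B$. Over a
small enough neighbourhood of $b$ this combination has two properties:
\begin{enumerate}[\indent i)]
\item at each point of $\Gamma$ its germ on $Y$ is $t-1$;
\item at each point $y'\in Y_B\setminus\Gamma$ its germ is $wt$, where
$\re\bigl(w(y')/u(y')\bigr)>0$.
\end{enumerate}

Patch these combinations by a smooth partition of unity on $B$. We obtain
\[
\theta=\sum_j c_j\theta_j,\qquad c_j\in C^\infty(B,\R).
\]
The inequality in ii) is preserved by convex combinations. Hence for every
$y\in Y_B\setminus M_1$, lying over $b$ say, the element $\sum c_j(b)\theta_j$
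generates $\cJ$ at $y$. Near each point of $M_1$, property i) shows that
$\theta-(t-1)$ is a combination of the components of $\Phi$, with coefficients
smooth in $b$ and holomorphic in $(v,t)$. So $M_1$ is also a sheet of
$(\Phi,\theta)$.

\smallskip\noindent
\textbf{Step 3: an algebraic equation.}
Approximate the $c_j$ in $C^\infty(B)$ by regular functions
$\wt c_j\in\R[P_0]$. Put $\wt\theta=\sum\wt c_j\theta_j\in\cJ$. Let
$X^*\subset Y$ be the closed subscheme defined by the annihilator of
$\cJ/(\wt\theta)$. Its points are those at which $\wt\theta$ does not generate
$\cJ$.

Whether $\sum a_j\theta_j$ generates $\cJ$ at $y$ depends only on the values of
the $a_j$ at $y$, and it is an open condition on these values and on $y$. Since
$Y_B$ is compact, $X^*_B$ lies in any prescribed neighbourhood of $M_1$ once the
approximation is good enough. In that neighbourhood $\cJ$ is the unit ideal, so
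$X^*$ is given by $\Phi=\wt\theta=0$. By transversality and
Remark~\ref{sheet}, $X^*_B$ consists of real points and is a manifold
$C^\infty$-close to $M_1$. Moreover $X^*$ is smooth of dimension $n-k$ at these
points.

Since $X^*$ is finite over $P_0$, it is smooth of dimension $n-k$ over a Zariski
neighbourhood $P'$ of $B$. Compactify its part over $P'$ and resolve the
singularities, without changing anything over $P'$. This gives a smooth
projective variety $\overline X$ and a morphism $g\colon\overline X\to P$ with
\[
g^{-1}(B)=X^*_B=\overline X(\R)\cong M.
\]
The induced immersion is algebraic, and it is as close to $f$ as we wish. \qed

\part{Concrete computations}

In this part $E=\MR$, and $*$ runs over the integers. Varieties stand for their
Real spaces of complex points.

\section{Quadrics without real points}

We use the computation of Hu and Kriz \cite{HK}; see also the Appendix of
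\cite{GM}. At the prime $2$, the spectrum $E$ is a wedge of spectra
$\Sigma^{j\rho}BP\R$. The coefficient ring of $BP\R$ is the subring of
\[
\Z_{(2)}[a,u^{\pm1},\bar v_1,\bar v_2,\dots]\big/
\bigl(\bar v_i\,a^{2^{i+1}-1},\ i\ge0\bigr),\qquad \bar v_0=2,
\]
generated by $a$ and the elements $\bar v_iu^{2^il}$, with $i\ge0$ and
$l\in\Z$. The degrees are $|a|=-\sigma$, $|u|=2-2\sigma$ and
$|\bar v_i|=(2^i-1)\rho$. Moreover $\pi_{*\rho}E$ is the Lazard ring, so all its
elements are algebraic classes of a point.

\begin{lem}\label{gap}
$\pi_{*\rho-e}E=0$ if $e=1$, or if $e=2^m+1$ with $m\ge1$.
\end{lem}

\begin{proof}
After inverting $2$ these groups inject into the odd homotopy groups of $MU$,
which vanish. So we work at $2$. Modulo $\rho$ the degrees of $a$, $u$ and
$\bar v_i$ are $1$, $4$ and $0$. A power of $a$ has non-negative degree. In any
other nonzero monomial in the generators, let $i$ be the least index that
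occurs. Its degree is $s+2^{i+2}l$, with $0\le s\le2^{i+1}-2$. If this equals
$-e$, then $s+1$ is congruent to $0$ or to $-2^m$ modulo $2^{i+2}$. These
residues are $0$ or at least $2^{i+1}$, a contradiction.
\end{proof}

Let $S(r\sigma)$ be the sphere $S^{r-1}$ with the antipodal involution. The
cofibration $S(r\sigma)_+\to S^0\to S^{r\sigma}$ gives exact sequences
\[
\pi_{*\rho-j}E\longrightarrow E^{*\rho+j}(S(r\sigma))\longrightarrow
\pi_{*\rho-j-r-1}E .
\]
By Lemma~\ref{gap} we obtain
\begin{align}
&E^{*\rho+1}(S(r\sigma))=0&&\text{for }r=2^{m+1}-1,\ m\ge0,\label{odd}\\
&\pi_{*\rho}E\to E^{*\rho}(S(r\sigma))\text{ is onto}&&\text{for }r=2^m,\ m\ge1.
\label{even}
\end{align}

Let $Q_\ell\subset\PP^{\ell-1}$ be the quadric $x_1^2+\dots+x_\ell^2=0$, where
$\ell\ge2$. Conjugation acts freely on it, and the quotient is the Grassmannian
of $2$-planes in $\R^\ell$.

\begin{lem}\label{degree}
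For $r=2^{m+1}-1$ there is a Real map $\kappa\colon Q_{2^m+1}\to S(r\sigma)$
that induces an isomorphism of $H^*(S^{r-1};\Z)$ onto
$(H^0+H^{\rm top})(Q_{2^m+1};\Z)$.
\end{lem}

\begin{proof}
For $m=0$ both spaces consist of two interchanged points. Let $m\ge1$. The
quadric is a free manifold of real dimension $r-1$, so a Real map exists by
obstruction theory. Modulo $2$, its degree is the number $w_1^{r-1}$ of the
Grassmannian. This is the Catalan number $C_{2^m-1}$, which is odd. Both
involutions reverse orientation, so modifying the map on two conjugate discs
changes the degree by $\pm2$. Hence the degree can be made equal to $1$.
\end{proof}

A sum of squares is an excellent quadratic form. So Rost's theorem \cite{Ro},
see also \cite{KM}, applies to $Q_\ell$. It says that the Chow motive of
$Q_\ell$ is a direct sum of Tate twists of Rost motives $R_{m_i}$, with
$2^{m_i}<\ell$. Here $R_m$ is a direct summand of the motive of $Q_{2^m+1}$,
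with singular cohomology $H^0+H^{\rm top}$. We only need the following
consequence. There are homogeneous algebraic cycles $\beta_i$ on
$Q_{2^{m_i}+1}\times Q_\ell$ that induce an isomorphism
\begin{equation}\label{rost}
\bigoplus_i\,(H^0+H^{\rm top})(Q_{2^{m_i}+1};\Z)\ \cong\ H^*(Q_\ell;\Z).
\end{equation}

\begin{prop}\label{quadric}
$E^{*\rho+1}(Q_\ell)=0$, and every class in $E^{*\rho}(Q_\ell)$ is algebraic.
\end{prop}

\begin{proof}
Resolve the singularities of the components of $\beta_i$. Pulling back and
pushing forward then gives a correspondence in $E$-cohomology, and this
correspondence preserves algebraic classes. Compose it with the pull-back by
the map $\kappa$ of Lemma~\ref{degree}. We obtain a map of $E$-modules
\[
\bigvee_i\Sigma^{j_i\rho}F\bigl(S(r_i\sigma)_+,E\bigr)\longrightarrow
F\bigl((Q_\ell)_+,E\bigr),\qquad r_i=2^{m_i+1}-1,
\]
for suitable integers $j_i$, where $F$ denotes the function spectrum.

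Forgetting the involution, this is a map of finitely generated free
$MU$-modules. By \eqref{rost} it is an isomorphism modulo the augmentation
ideal, so it is an equivalence. Since the involutions on the spaces are free,
the fixed points of these function spectra are their homotopy fixed points.
Hence the map is an equivariant equivalence, and \eqref{odd} gives the first
statement.

We prove the second statement by induction on $\ell$. For $\ell=2$ we have
$Q_2=\operatorname{Spec}\C$, and $E^{*\rho}(Q_2)=MU^{2*}$ is generated by
complex projective varieties.

Let $\ell=2^m+1$ with $m\ge1$. The complement of the hyperplane section
$Q_{\ell-1}$ is the affine quadric $z_1^2+\dots+z_{2^m}^2=-1$. It
deformation retracts equivariantly onto $S(2^m\sigma)$. By \eqref{even} and the
Gysin sequence, every class is the sum of a class pulled back from a point and
a class pushed forward from $Q_{\ell-1}$. Both are algebraic.

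For any other $\ell$ we have $2^{m_i}+1<\ell$ for all $i$. By the equivalence
above, every class is a sum of images of classes on these smaller quadrics under
algebraic correspondences.
\end{proof}

\section{Projective spaces and spheres}\label{last}

\begin{proof}[Proof of Theorem~\ref{vanish}]
In both cases $P(\C)\setminus P(\R)$ is, equivariantly, an open tubular
neighbourhood of a smooth divisor $Q_{n+1}$. For $\PP^n$ this divisor is
$\sum x_i^2=0$. For the quadric it is the section $x_0=0$. (In both cases
$O(n+1)$ acts with an interval as orbit space, and the two end orbits are
$P(\R)$ and the divisor.) By the Thom isomorphism and
Proposition~\ref{quadric},
\[
E^{k\rho+1}\bigl(P(\C),P(\R)\bigr)\cong E^{(k-1)\rho+1}(Q_{n+1})=0 .
\]
So every class in $E^{k\rho}(P(\R))$ extends to $P(\C)$. It remains to show that
$E^{*\rho}(P(\C))$ consists of algebraic classes.

For $\PP^n$ this is the projective bundle formula: the group is generated over
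$\pi_{*\rho}E$ by the powers of the hyperplane class.

Let $P$ be the quadric. If $n=1$, then $P\cong\PP^1$, so let $n\ge2$. Let $C$ be
the tangent hyperplane section at a real point $p$. Then $P\setminus C\cong\A^n$,
and $C\setminus p$ is a line bundle over $Q_n$. The blow-up $\wt C$ of $C$ at
$p$ is a $\PP^1$-bundle over $Q_n$.

Take $x\in E^{k\rho}(P(\C))$. After subtracting a class pulled back from a
point, $x$ vanishes on $\A^n$. By the Gysin sequence, its restriction to
$P\setminus p$ is then the push-forward of a class on $C\setminus p$. That class
is pulled back from $Q_n$, so by Proposition~\ref{quadric} it extends to an
algebraic class on $\wt C$. Subtract the push-forward of this extension. The
remainder vanishes on $P\setminus p$, so it is pushed forward from $p$. Thus $x$
is algebraic.
\end{proof}

\section{Final remarks and open problems}

\subsection{Comparison with unoriented bordism}

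Passing to geometric fixed points gives a homomorphism from $\MR^{k\rho}(B)$ to
the unoriented cobordism group $\mathfrak N^k(B)$. It sends $[f]$ to the bordism
class of $f$. The fibre of the corresponding map of spectra is the homotopy
orbit spectrum of $\Sigma^{k\rho}\MR$, which is $(2k-1)$-connected. So the
homomorphism is bijective when $n<2k$, that is, when imaginary double points
are generically absent. In that range Theorem~\ref{main} recovers Benoist's
criterion. His counterexamples outside that range show that Real cobordism
cannot be replaced by unoriented bordism in Theorem~\ref{main}.

\subsection{Open problems}

\begin{enumerate}[\bf 1)]
\item For which other varieties $P$, for example Grassmannians and products of
projective spaces, is every class in $\MR^{*\rho}(P(\R))$ algebraic?
\item A real Whitney umbrella is always accompanied by imaginary double points,
which form its handle. Determine which $\tau$-cobordism classes, in the sense of
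\cite{Sz}, have algebraic representatives with a prescribed list of imaginary
multisingularities.
\item Bound the degree of the algebraic set in Theorem~\ref{nash} in terms of
the geometry of the submanifold. Our proof gives no such bound.
\end{enumerate}

\end{document}
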